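\documentclass[letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{obs}[thm]{Observation}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{cla}{Claim}

\DeclareMathOperator{\proj}{proj}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ve}{\varepsilon}
\newcommand{\rs}{{\upharpoonright}}

\title{Algorithmic information and a ZFC counterexample to Marstrand's projection theorem for arbitrary sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Marstrand proved that an analytic plane set of Hausdorff dimension greater than $1$ has a projection of positive length in almost every direction. The published counterexamples among non-analytic sets, beginning with Davies's in 1979, assume the continuum hypothesis or more. We remove this assumption in two steps.
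\begin{enumerate}
\item We prove a compression theorem for Kolmogorov complexity along an ultrafilter. If every set of a given cardinality can be compressed by a constant factor relative to some oracle, then, relative to one oracle, all members of such a set have long prefixes of logarithmic complexity.
\item We combine this theorem with the point-to-set principle to prove, in ZFC, that there is a plane set of Hausdorff dimension $2$ whose projection has measure zero for a set of directions of full outer measure. The same holds for projections of $\R^d$ onto $m$-dimensional subspaces, for all $1\le m<d$.
\end{enumerate}
\end{abstract}

\section{Introduction}

Algorithmic information theory has been used to show that several theorems about the dimensions of Borel sets remain true for arbitrary sets. This paper uses it for the opposite purpose. We show, from the usual axioms of set theory (ZFC) and no others, that Marstrand's projection theorem does not remain true for arbitrary sets.

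In 1954 Marstrand~\cite{Mars54} proved two facts about the orthogonal projections of a plane set $E$ onto lines. In their modern form, both assume that $E$ is analytic.
\begin{enumerate}
\item[(I)] If $\dim_H(E)>1$, then almost every projection of $E$ has positive Lebesgue measure.
\item[(II)] If $\dim_H(E)\le1$, then almost every projection of $E$ has Hausdorff dimension $\dim_H(E)$.
\end{enumerate}
Mattila~\cite{Matt75} extended them to projections of $\R^d$ onto $m$-dimensional subspaces. Both statements make sense for every set $E$, provided that ``measure'' in (I) is read as outer measure.

Six decades later, J. Lutz and N. Lutz~\cite{LutLut18} proved their \emph{point-to-set principle}, which computes the Hausdorff dimension of a set from the relativized Kolmogorov complexities of its points. The principle requires no regularity of the set. N. Lutz~\cite{Lutz21} used it to remove the Borel hypothesis from an intersection formula. N. Lutz and Stull~\cite{LutStu18} used it to prove (II) for all sets whose Hausdorff and packing dimensions agree, and Stull~\cite{Stul22} enlarged that class further. Under the axiom of determinacy every set has compact subsets of nearly its own dimension~\cite{CrFiJa22}, so (I) and (II) then hold for all sets.

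Counterexamples have so far used both the axiom of choice and an additional axiom. Davies~\cite{Davi79} showed that the continuum hypothesis (CH) yields sets for which Marstrand's conclusions fail. Stull~\cite{Stul22} gave an algorithmic construction under CH of such sets in each dimension strictly between $1$ and $2$. Richter~\cite{Rich23}, and independently Slaman and Stull, made the counterexamples co-analytic under the stronger axiom $V=L$. In August 2026 Greenberg and Turetsky~\cite{GreTur26} recorded as open the question whether a counterexample can be built in ZFC. They concentrate on (II), remarking that many of their questions can also be asked about (I). Slaman~\cite[Problem 7.1]{Open26} poses a strong form of the question for (II).

We settle the question for (I). We prove in ZFC that there is a set $E\subseteq\R^2$ of Hausdorff dimension $2$ for which the directions with null projection form a set of \emph{full outer measure}, meaning a set that meets every Borel set of positive measure. The corresponding statement holds in all higher dimensions (Theorem~\ref{thm:main}). The Hausdorff and packing dimensions of our set agree, so the hypothesis under which N. Lutz and Stull recover (II) does not suffice for (I). Our theorem does not decide whether ZFC refutes (II).

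What does CH contribute to a construction like Davies's? It allows points and directions to be listed in order type $\omega_1$, as in Sierpi\'nski's counterexample to Fubini's theorem. Each point is adjusted to have an atypical projection in the countably many earlier directions, and each direction can ignore the countably many earlier points. We keep this plan, but we replace countability by an information-theoretic property. Call a set of binary sequences \emph{thin} if, relative to one oracle, each member has infinitely many prefixes whose complexity is at most a small multiple of the logarithm of their length. One point can be adjusted for a whole thin set of directions by changing a set of its digits of density zero. Such a change has no effect on the point's dimension relative to any oracle, so the point-to-set principle lets us make it at every point of a set without changing the set's Hausdorff dimension.

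The plan therefore needs an increasing chain of thin sets whose union is not null. We prove a dichotomy: either there is such a chain, or there is a set of full dimension \emph{all} of whose projections are null. Its proof considers the least cardinality $\kappa$ of a family of sequences of strings that no oracle compresses by half along a fixed ultrafilter. Smaller families can be compressed by half, which is exponentially weaker than what thinness requires. Our compression theorem closes this gap by a list-decoding argument.

Several of the ingredients have antecedents. Covering many sequences by one sequence of short lists is the method of slaloms from the set theory of the reals~\cite{BarJud95}. Shelah and Stepr\=ans~\cite{SheSte05} showed that, consistently, a set of positive dimension can have smaller cardinality than every non-null set, and our Lemma~\ref{lem:invisible} exploits an ultrafilter version of that situation. Lemma~\ref{lem:amplify} is an elementary counterpart of the recent theorem that the least cardinality of a set of positive $s$-dimensional Hausdorff measure is independent of $s\in(0,1)$~\cite{Goto26,Wang26}. We also use the standard random construction of list-decodable codes~\cite{Guru04} and the pairwise independent sampling of Chor and Goldreich~\cite{ChoGol89}.

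Section~\ref{sec:review} recalls what we need about Kolmogorov complexity. Section~\ref{sec:ultra} defines $\kappa$, and Section~\ref{sec:log} proves the compression theorem. Section~\ref{sec:dich} proves the dichotomy, from which Section~\ref{sec:proj} derives the counterexample. The proofs of one coding lemma and four claims are in the appendix.

\section{Complexity and Dimension}\label{sec:review}

We write $K^A(w)$ and $K^A(w|v)$ for the self-delimiting Kolmogorov complexity and conditional complexity of binary strings relative to an oracle $A\subseteq\N$. Logarithms are to base $2$. The first $k$ bits of a string or sequence $z$ form the string $z\rs k$, the fair-coin measure on $\{0,1\}^\infty$ is $\mu$, and the distance from a real number $v$ to the nearest integer is $\|v\|$. We use the following standard facts~\cite{LiVit08,DowHir10}.
\begin{itemize}
\item At most $2^s$ strings $w$ have $K^A(w)\le s$.
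\item If $A$ is the join of oracles $A_0,A_1,\ldots$, then $K^A\le K^{A_i}+O(1)$ for each $i$, with a constant depending on $i$.
\item Almost every $z\in\{0,1\}^\infty$ is \emph{random relative to} $A$, meaning that $K^A(z\rs k)\ge k-O(1)$.
\item The \emph{chain rule} $K^A(v,w)=K^A(v)+K^A(w|v)+O(\log k)$ holds for strings $v,w$ of length at most $k$.
\end{itemize}

For $x\in\R^d$, let $K^A_r(x)$ be the least complexity, relative to $A$, of a rational point at distance less than $2^{-r}$ from $x$, and let $\dim^A(x)=\liminf_{r\to\infty}K^A_r(x)/r$.

\begin{thm}[Point-to-set principle~\cite{LutLut18}]\label{thm:pts}
Every $E\subseteq\R^d$ satisfies
\[\dim_H(E)=\min_{A\subseteq\N}\ \sup_{x\in E}\ \dim^A(x)\,.\]
\end{thm}

For $z=z_1z_2\cdots\in\{0,1\}^\infty$, let $\varphi_d(z)\in[0,1]^d$ be the point whose $i$th coordinate has binary digits $z_i,z_{i+d},z_{i+2d},\ldots$. The map $\varphi_d$ carries $\mu$ to Lebesgue measure. With $O(\log r)$ extra bits one can pass from $z\rs dr$ to a $2^{-r}$-approximation of $\varphi_d(z)$, and from any such approximation back to $z\rs dr$. Hence
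\begin{equation}\label{eq:digits}
\dim^A(\varphi_d(z))=d\cdot\liminf_{k\to\infty}\frac{K^A(z\rs k)}{k}\,.
\end{equation}

\section{Compression Along an Ultrafilter}\label{sec:ultra}

Fix a nonprincipal ultrafilter $\cU$ on $\N$. A statement holds \emph{for most} $n$ if the set of $n$ satisfying it belongs to $\cU$. Let $t_0=1$ and $t_{n+1}=2^{t_n}$. We work with three kinds of sequences.
\begin{itemize}
\item A \emph{scale} is a sequence $r=(r_n)$ of natural numbers for which there is a $j\in\N$ with $t_{n-j}\le r_n\le t_{n+j}$ for most $n$.
\item A \emph{word} is a sequence $y=(y_n)$ of binary strings whose length $|y|=(|y_n|)$ is a scale.
\item A \emph{list} is a sequence $Z=(Z_n)$ of finite sets of strings. Its \emph{size} is the sequence $|Z|=(|Z_n|)$.
\end{itemize}

We use the usual ultrapower convention. \emph{Operations on sequences are applied term by term, and relations between sequences are asserted for most $n$.} For example, $K^A(y)\le r/n$ means that $K^A(y_n)\le r_n/n$ for most $n$. Since $\cU$ is an ultrafilter, the failure of this relation is equivalent to $K^A(y)>r/n$. A sequence need only be defined for most $n$, and constants in $O(\cdot)$ never depend on $n$.

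A list $Z$ \emph{covers} a set $Y$ of words if $y\in Z$ for every $y\in Y$. Note that the set of $n$ with $y_n\in Z_n$ may depend on $y$.

\begin{obs}\label{obs:scales}
Let $r$ and $s$ be scales, and let $c>0$ be real.
\begin{enumerate}
\item The sequences $r+s$, $rs$, $\lfloor cr\rfloor$, $2^r$, and $\lfloor\log r\rfloor$ are scales, as is every integer sequence between $r$ and $s$. Also, $r\ge2^n$.
\item There is an $M\in\cU$ such that $r_{n'}\le s_n$ for all $n'<n$ in $M$.
\end{enumerate}
\end{obs}

The first part follows from the growth of $t_n$. For the second, choose $j\ge1$ such that $r_n\le t_{n+j}$ and $s_n\ge t_{n-j}$ on a set in $\cU$, and intersect that set with the residue class modulo $2j$ that belongs to $\cU$.

For real $\rho>0$, a set $Y$ of words is \emph{$\rho$-compressible} if there is an oracle $A$ such that $K^A(y)\le\rho|y|$ for every $y\in Y$. Joining oracles gives the following.

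\begin{obs}\label{obs:union}
A countable union of $\rho$-compressible sets is $\rho'$-compressible for every $\rho'>\rho$.
\end{obs}

A single word has complexity $O(\log n)$ relative to an oracle that encodes it, so every countable set of words is $\frac12$-compressible. By counting, the set of all words is not. Define
\[\kappa=\text{the least cardinality of a set of words that is not $\tfrac12$-compressible}\,.\]
Then $\aleph_1\le\kappa\le2^{\aleph_0}$. A set is \emph{small} if its cardinality is less than $\kappa$.

If $s$ is a scale and $K^A(y)\le s$, then we can pad a shortest program for $y$ with zeros to obtain a word of length $s$. We call this word a \emph{padded program} for $y$. Since programs are self-delimiting, $y$ can be computed from it using $A$. Compressing padded programs shows that the constant $\frac12$ plays no special role.

\begin{lem}\label{lem:amplify}
Let $0<\rho<1$. Every small set of words is $\rho$-compressible, and some set of at most $\kappa$ words is not $\rho$-compressible.
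\end{lem}

\begin{proof}
Let $\lambda$ be a cardinal, and call $\sigma>0$ \emph{achievable} if every set of at most $\lambda$ words is $\sigma$-compressible. Suppose that $\sigma$ and $\tau$ are achievable, and let $Y$ be such a set. Choose $A$ so that each $y\in Y$ has a padded program of length $\lfloor\sigma|y|\rfloor$, and choose $A'$ to compress these padded programs by the factor $\tau$. Then
\[K^{A\oplus A'}(y)\le\sigma\tau|y|+O(1)\]
for all $y\in Y$, so every number greater than $\sigma\tau$ is achievable. It follows that if one number below $1$ is achievable, then all positive numbers are. Now $\frac12$ is achievable when $\lambda<\kappa$, and it is not when $\lambda=\kappa$.
\end{proof}

\section{From Linear to Logarithmic Descriptions}\label{sec:log}

This section shows that small sets admit far better compression than Lemma~\ref{lem:amplify} provides, if each word may be cut at a length of our choosing.

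\begin{thm}[Compression theorem]\label{thm:log}
Let $r$ be a scale, let $Y$ be a small set of words of length at least $2^r$, and let $\ve>0$. There is an oracle $A$ such that, for every $y\in Y$, some scale $a$ with $r\le a\le2^r$ satisfies
\[K^A(y\rs a)\le\ve\log a\,.\]
\end{thm}

The proof uses a code with the property that a message is simple whenever many symbols of its codeword are simple. The code is constructed in the appendix.

\begin{lem}\label{lem:code}
There are a constant $c_0$ and functions
\[h_{k,s}:\{0,1\}^k\times\{0,1\}^s\to\{0,1\}^{4s}\,,\]
computable uniformly in the positive integers $k$ and $s$, with the following property. For every oracle $A$ and every $y\in\{0,1\}^k$, if $K^A(h_{k,s}(y,p))\le s$ for at least $k$ strings $p$, then $K^A(y)\le3s+c_0$.
\end{lem}

For a scale $k$, call a set of words \emph{$k$-spread} if no list of size less than $k$ covers it. A spread set of short words can be used to compress long words.

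\begin{lem}\label{lem:probe}
Let $\lambda<\kappa$ be infinite. For each $\iota<\lambda$, let $y^\iota$ be a word, let $s^\iota$ be a scale, and let $P^\iota$ be a $|y^\iota|$-spread set of at most $\lambda$ words of length $s^\iota$. Then there is an oracle $A$ such that $K^A(y^\iota)\le4s^\iota$ for all $\iota<\lambda$.
\end{lem}

\begin{proof}
There are at most $\lambda$ words of the form $h_{|y^\iota|,s^\iota}(y^\iota,p)$ with $\iota<\lambda$ and $p\in P^\iota$. By Lemma~\ref{lem:amplify}, some oracle $A$ compresses them all by the factor $\frac14$. For each $\iota$, the list
\[\big\{p\in\{0,1\}^{s^\iota}:K^A\big(h_{|y^\iota|,s^\iota}(y^\iota,p)\big)\le s^\iota\big\}\]
then covers $P^\iota$, so its size is at least $|y^\iota|$. Lemma~\ref{lem:code} gives $K^A(y^\iota)\le3s^\iota+c_0\le4s^\iota$.
\end{proof}

In the proof of Theorem~\ref{thm:log}, the length $a$ is essentially the size of a list of this kind, and we use that size twice. Since the list has at least $a$ members, the prefix $y\rs a$ can be decoded. Since it has fewer than $2a$ members, numbering them produces a spread set of words of length about $\log a$.

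\begin{proof}[Proof of Theorem~\ref{thm:log}]
It suffices to obtain the bound $K^A(y\rs a)\le5\lfloor\log a\rfloor$. Lemma~\ref{lem:amplify}, applied with $\rho=\min\{\ve,1\}/6$ to the padded programs of this length, then gives the theorem.

Let $P=\{y\rs r:y\in Y\}$. Suppose first that a list of size less than $r^3$ covers $P$. Relative to an oracle encoding the list, $y\rs r$ is described by $n$ and its position in the list. This takes $3\log r+O(\log n)\le5\lfloor\log r\rfloor$ bits, so we may take $a=r$.

Assume now that $P$ is $r^3$-spread. Put $s=5r$. For $y\in Y$ and $p$ of length $r$, let
\[H_i(y,p)=h_{2^i,s}\big(y\rs2^i,\,p0^{4r}\big)\qquad(0\le i\le r)\,,\]
and let $H(y,p)$ be the concatenation of these $r+1$ blocks. Its length is $20r(r+1)\le r^3$. Lemma~\ref{lem:probe}, with $P$ as every spread set, gives an oracle $A_1$ such that
\[K^{A_1}(H(y,p))\le4r\qquad\text{for all $y\in Y$ and $p\in P$}\,.\]
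Each block is computable from $H(y,p)$, $r$, and $i$, so its complexity is at most $4r+O(\log r)\le s$, uniformly in $i$. Thus, for each $y\in Y$, the list
\[Z(y)=\big\{p\in\{0,1\}^r:K^{A_1}(H_i(y,p))\le s\text{ for all }i\le r\big\}\]
covers $P$. It follows that $r^3\le|Z(y)|\le2^r$. Let $a=a(y)$ be the largest power of $2$ not exceeding $|Z(y)|$, so that $r\le a\le2^r$. Applying Lemma~\ref{lem:code} to the block with $i=\log a$ gives
\[K^{A_1}(y\rs a)\le3s+c_0\le20r\,.\]
Let $y^*$ be a padded program of length $20r$ for $y\rs a$.

Since $|Z(y)|<2a$, we can label the members of $Z(y)$ by distinct strings of length $1+\log a$. Let $P(y)$ be the set of words that label members of $P$. A list covering $P(y)$ yields a list, no larger, that covers $P$. Hence $P(y)$ is $r^3$-spread, and in particular $|y^*|$-spread. A second application of Lemma~\ref{lem:probe} gives an oracle $A_2$ such that $K^{A_2}(y^*)\le4(1+\log a(y))$ for all $y\in Y$. Therefore
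\[K^{A_1\oplus A_2}(y\rs a)\le4\log a+O(1)\le5\log a\,.\qedhere\]
\end{proof}

\section{Invisible Sets and Thin Chains}\label{sec:dich}

Fix $d\ge2$. For $x=(x_1,x')\in\R\times\R^{d-1}$ and $\theta\in\R^{d-1}$, let
\[\pi_\theta(x)=x_1+\theta\cdot x'\,.\]
A set $E\subseteq\R^d$ is \emph{invisible} if $\pi_\theta(E)$ is Lebesgue null for every $\theta$.

A set $X\subseteq\{0,1\}^\infty$ is \emph{thin} if there is an oracle $A$ such that every $z\in X$ satisfies
\begin{equation}\label{eq:thin}
K^A(z\rs k)\le\tfrac15\log k\quad\text{for infinitely many }k\in\N\,.
\end{equation}
A \emph{thin chain} is a sequence $(X_\xi)_{\xi<\kappa}$ of thin sets, nondecreasing under inclusion, whose union has full outer measure.

\begin{thm}\label{thm:dich}
There is an invisible subset of $\R^d$ of Hausdorff dimension $d$, or there is a thin chain.
\end{thm}

Each alternative comes from a lemma. The first applies when some set of $\kappa$ words resists compression by a constant factor, although every set of $\kappa$ shorter words can be compressed very slightly.

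\begin{lem}\label{lem:invisible}
Let $0<\ve\le1/(3d^2)$. Let $\Lambda=(\Lambda_n)$ be a sequence of nonempty finite subsets of $\N$ such that $\min\Lambda$ and $\max\Lambda$ are scales, and let $\ell\le\ve\min\Lambda$ be a scale. Assume the following.
\begin{enumerate}
\item[(a)] Some set $Y$ of at most $\kappa$ words, all with lengths in $\Lambda$, is not $(1-\ve^2)$-compressible.
\item[(b)] Every set of at most $\kappa$ words of length $\ell$ is covered by a list of size at most $2^\ell/(n^2|\Lambda|)$.
\end{enumerate}
Then there is an invisible set $E\subseteq\R^d$ with $\dim_H(E)\ge(1-2\ve)d$.
\end{lem}

\begin{proof}
Say that $z\in\{0,1\}^\infty$ \emph{follows} a word $y$ if, for most $n$, the sequence $z$ agrees with $y_n$ at all positions in the interval $(\ve|y_n|,|y_n|]$. Let
\[E=\{\varphi_d(z):z\text{ follows some }y\in Y\}\,.\]
The two claims below are proven in the appendix. The first comes from (a), by putting random bits in the unconstrained positions. For the second, we multiply $\pi_\theta(x)$ by an integer chosen so that the unconstrained leading digits of $x$ contribute almost nothing modulo $1$. The first $\ell$ digits of the fractional part are then essentially determined by $y$, and (b) confines them to a short list.

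\begin{cla}\label{cla:dim}
For every oracle $A$, some $x\in E$ has $\dim^A(x)\ge(1-2\ve)d$.
\end{cla}

\begin{cla}\label{cla:null}
The set $E$ is invisible.
\end{cla}

These claims and Theorem~\ref{thm:pts} prove the lemma.
\end{proof}

The second lemma applies when even slight compression fails.

\begin{lem}\label{lem:chain}
Let $\ell$ be a scale. Assume that some set $Y$ of at most $\kappa$ words of length $2\ell$ is not covered by any list of size at most $2^{2\ell}/n^2$. Then there is a thin chain.
\end{lem}

\begin{proof}
Write $Y=\{y^\eta:\eta<\kappa\}$, allowing repetitions. Define the scales
\[r=\lfloor\log\ell\rfloor\,,\qquad u=\lfloor\log\log r\rfloor\,,\qquad g=4^u\le(\log r)^2\,.\]
Identify $\{0,1\}^\ell$ with the field of $2^\ell$ elements, and fix distinct elements $e_1,\ldots,e_g$ of it. Regard a string $y$ of length $2\ell$ as a pair $(\alpha,\beta)$ of field elements, and call the strings
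\[\gamma_i(y)=\alpha+e_i\beta\qquad(1\le i\le g)\]
the \emph{samples} of $y$. Let $X_\xi$ be the set of all $z\in\{0,1\}^\infty$ for which there is an $\eta\le\xi$ such that, for most $n$, the bits of $z$ at the positions in $(u_n,u_n+\ell_n]$ form a sample of $y^\eta_n$. These sets are nondecreasing in $\xi$.

The next two claims, also proven in the appendix, complete the proof. The first is an application of Theorem~\ref{thm:log}. The second holds because, for all but a few strings $y$, some sample of $y$ nearly preserves the density of a given closed set.

\begin{cla}\label{cla:thin}
For every $\xi<\kappa$, the set $X_\xi$ is thin.
\end{cla}

\begin{cla}\label{cla:outer}
The set $\bigcup_{\xi<\kappa}X_\xi$ meets every closed set of positive measure.\qedhere
\end{cla}
\end{proof}

We now show that one of the lemmas applies. Lemma~\ref{lem:invisible} is used twice, first to pass from words of many lengths to words of one length, and then to remove the factor $|\Lambda|$.

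\begin{proof}[Proof of Theorem~\ref{thm:dich}]
Assume that no invisible set has dimension $d$. Countable unions of invisible sets are invisible, so we can fix $0<\ve\le1/(3d^2)$ such that every invisible set has dimension less than $(1-2\ve)d$. For this $\ve$, hypothesis (b) of Lemma~\ref{lem:invisible} fails whenever hypothesis (a) holds.

By Lemma~\ref{lem:amplify}, some set of at most $\kappa$ words is not $(1-\ve^2/4)$-compressible. Each of its members satisfies $t_{n+j}\le|y|\le t_{n+j+1}$ for some $j\in\Z$. By Observation~\ref{obs:union}, there is one $j$ for which the corresponding members form a set $Y_0$ that is not $(1-\ve^2/3)$-compressible. Let $t$ be the scale $(t_{n+j})$, and let $\Lambda$ consist of the powers of $2$ in $[t,2^t]$. Then $|\Lambda|\le t$.

For $y\in Y_0$, let $y'$ be the longest prefix of $y$ with length in $\Lambda$, so that $|y'|\ge|y|/2$. If $K^A(y')\le(1-\ve^2)|y'|$, then
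\[K^A(y)\le|y|-\ve^2|y'|+O(\log|y|)\le(1-\ve^2/3)|y|\,.\]
The set $\{y':y\in Y_0\}$ therefore satisfies (a). So (b) fails for the scale $\ell'=\lfloor\ve t\rfloor$, and some set $Y_1$ of at most $\kappa$ words of length $\ell'$ is not covered by any list of size at most $2^{\ell'}/(n^2t)$.

For every oracle $A$, the strings $w$ with $K^A(w)\le(1-\ve^2)\ell'$ form a list of size at most $2^{(1-\ve^2)\ell'}\le2^{\ell'}/(n^2t)$. Hence $Y_1$ is not $(1-\ve^2)$-compressible, so it satisfies (a) with $\Lambda=\{\ell'\}$. Now (b) fails for the scale $2\ell$, where $\ell=\lfloor\ve\ell'/2\rfloor$. This failure is exactly the hypothesis of Lemma~\ref{lem:chain}, so there is a thin chain.
\end{proof}

\section{Projections of Arbitrary Sets}\label{sec:proj}

We can now prove our main theorem. Let $G(d,m)$ be the space of $m$-dimensional subspaces of $\R^d$, with its rotation-invariant probability measure, and let $\proj_V$ be orthogonal projection onto $V$.

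\begin{thm}[ZFC]\label{thm:main}
For every $d\ge2$ there is a set $E\subseteq\R^d$ with $\dim_H(E)=d$ such that, for all $1\le m<d$, the set
\[\{V\in G(d,m):\proj_V(E)\text{ has $m$-dimensional Lebesgue measure }0\}\]
has full outer measure in $G(d,m)$.
\end{thm}

The following lemma carries out the plan described in the introduction.

\begin{lem}\label{lem:adjust}
If there is a thin chain, then there are a set $E\subseteq\R^d$ with $\dim_H(E)=d$ and a set $\Theta\subseteq\R^{d-1}$ of full outer measure such that $\pi_\theta(E)$ is null for every $\theta\in\Theta$.
\end{lem}

\begin{proof}
Let $(X_\xi)_{\xi<\kappa}$ be a thin chain with union $X$, and let the oracle $A_\xi$ witness that $X_\xi$ is thin. Put
\[\Theta_\xi=\Z^{d-1}+\varphi_{d-1}(X_\xi)\qquad\text{and}\qquad\Theta=\bigcup_{\xi<\kappa}\Theta_\xi\,.\]
Since $\varphi_{d-1}$ preserves measure, $\Theta$ has full outer measure.

We first turn each oracle $A_\xi$ into a sequence of guesses $\theta^\xi_1,\theta^\xi_2,\ldots$. Given $j\ge1$, delete the leading $1$ from its binary representation. If a prefix of the remaining string is a program, relative to $A_\xi$, for a point of $\Q^{d-1}$, let $\theta^\xi_j$ be that point. Otherwise let $\theta^\xi_j=0$. Then every $\theta\in\Theta_\xi$ satisfies
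\begin{equation}\label{eq:guess}
|\theta-\theta^\xi_j|\le2^{-j^4}\quad\text{for infinitely many }j\,.
\end{equation}
Indeed, by (\ref{eq:thin}) there are arbitrarily large $k$ for which a rational point within $O(2^{-k/(d-1)})$ of $\theta$ has a program of length at most $\frac15\log k+O(1)$. Padding this program to length $\lfloor\frac29\log k\rfloor$ gives an index $j$ with $\frac12k^{2/9}\le j\le2k^{2/9}$, and $j^4=o(k)$.

Next we adjust the points. For $z\in X$, let $\xi(z)$ be the least $\xi$ with $z\in X_\xi$, and write $\varphi_d(z)=(x_1,x')$. For every $j\ge1$, overwrite digits $j^3+1,\ldots,j^3+j$ of $x_1$ with the first $j$ binary digits of the fractional part of
\[-2^{j^3}\,\theta^{\xi(z)}_j\cdot x'\,.\]
These blocks of digits are disjoint. Let $\tilde z$ be the resulting sequence, and let
\[E=\{\varphi_d(\tilde z):z\in X\}\,.\]
By construction, the point $\varphi_d(\tilde z)=(\tilde x_1,x')$ satisfies
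\begin{equation}\label{eq:adjust}
\big\|2^{j^3}\big(\tilde x_1+\theta^{\xi(z)}_j\cdot x'\big)\big\|\le2^{-j}\quad\text{for all }j\ge1\,.
\end{equation}

The overwritten positions form a fixed computable set, and $O(k^{2/3})$ of them are among the first $k$ positions. So (\ref{eq:digits}) gives
\begin{equation}\label{eq:same}
\dim^A(\varphi_d(\tilde z))=\dim^A(\varphi_d(z))
\end{equation}
for every oracle $A$ and every $z\in X$. For every $A$, the set $X$ contains a sequence that is random relative to $A$, since $X$ has full outer measure. The point-to-set principle now shows that $\dim_H(E)=d$.

Finally, fix $\eta<\kappa$ and $\theta\in\Theta_\eta$, and divide $E$ into two parts. If $\xi(z)<\eta$, then $z\in X_\eta$, so $\dim^{A_\eta}(\varphi_d(\tilde z))=0$ by (\ref{eq:digits}), (\ref{eq:thin}), and (\ref{eq:same}). By the point-to-set principle these points form a set of Hausdorff dimension $0$, and its image under $\pi_\theta$ is null. If $\xi(z)\ge\eta$, then $\theta\in\Theta_{\xi(z)}$. By (\ref{eq:guess}) and (\ref{eq:adjust}), infinitely many $j$ then satisfy
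\[\big\|2^{j^3}\pi_\theta(\varphi_d(\tilde z))\big\|\le2^{-j}+\sqrt d\;2^{j^3-j^4}\le2^{1-j}\,.\]
So $\pi_\theta$ maps all these points into the set
\[\big\{v\in\R:\|2^{j^3}v\|\le2^{1-j}\text{ for infinitely many }j\big\}\,,\]
which is null by the Borel--Cantelli lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:dich} and Lemma~\ref{lem:adjust}, there are a set $E\subseteq\R^d$ of dimension $d$ and a set $\Theta\subseteq\R^{d-1}$ of full outer measure such that $\pi_\theta(E)$ is null for all $\theta\in\Theta$.

Let $1\le m<d$, and let $\mathcal V\subseteq G(d,m)$ be a compact set of positive measure. The set $S$ of unit vectors that lie in some member of $\mathcal V$ is compact and symmetric. It has positive spherical measure, because a uniformly random unit vector in a uniformly random subspace is uniformly distributed on the sphere. Hence the set of $\theta$ for which $(1,\theta)$ is a multiple of a member of $S$ is closed and has positive Lebesgue measure. It therefore meets $\Theta$.

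Choose $\theta\in\Theta$ and $V\in\mathcal V$ with $(1,\theta)\in V$. Then $\pi_\theta=\pi_\theta\circ\proj_V$, so a nonzero linear functional on $V$ maps $\proj_V(E)$ onto the null set $\pi_\theta(E)$. By Fubini's theorem, $\proj_V(E)$ is null in $V$. The set in the theorem thus meets every compact set of positive measure, as required.
\end{proof}

The obstacle to treating Marstrand's statement (II) in the same way is visible in Lemma~\ref{lem:adjust}. To make a projection null, each guess needs only a short block of digits, and a fixed power of $k$ such blocks fit among the first $k$ digits. To lower the dimension of a projection, each guess would need a constant fraction of the digits up to its position. This leaves room for only $O(\log k)$ guesses, whereas Theorem~\ref{thm:log} reduces their number only to $k^\ve$.

\section{Conclusion}

The positive-measure conclusion of the Marstrand--Mattila projection theorem fails for some set in every model of ZFC, so no consistent strengthening of ZFC can remove the regularity hypothesis from that theorem. We leave open whether ZFC also provides a plane set for which (II) fails in a non-null set of directions. The compression theorem does not mention projections, and it may be useful for removing CH from other transfinite constructions in geometric measure theory.

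\appendix
\section{Appendix}

\subsection{Proof of Lemma~\ref{lem:code}}

\begin{proof}
Fix positive integers $k$ and $s$, and let $L=5\cdot2^s$. Given a function $h:\{0,1\}^k\times\{0,1\}^s\to\{0,1\}^{4s}$, say that $y$ \emph{matches} a set $T\subseteq\{0,1\}^{4s}$ if $h(y,p)\in T$ for at least $k$ strings $p$. We first find an $h$ for which every $T$ with $|T|\le2^s$ is matched by fewer than $L$ strings. It is enough to consider sets with $|T|=2^s$.

Choose the values of $h$ independently and uniformly. A given $y$ matches a given $T$ with probability at most $(2^s)^k(2^{-3s})^k=2^{-2sk}$, and these events are independent for distinct $y$. The probability that some $T$ is matched by $L$ distinct strings is therefore at most
\[2^{4s2^s}\cdot2^{kL}\cdot2^{-2skL}\le2^{4s2^s-sL}<1\,.\]
So a suitable $h$ exists. Let $h_{k,s}$ be the first one found by exhaustive search.

For an oracle $A$, the set $T=\{w\in\{0,1\}^{4s}:K^A(w)\le s\}$ has at most $2^s$ members. The strings that match it can be enumerated from $k$ and $s$ using $A$. If $y$ matches $T$, then $k\le2^s$. So $y$ is described by $s$, by $s+1$ bits for $k$, and by $s+3$ bits for its position in the enumeration. This takes at most $3s+c_0$ bits, for an absolute constant $c_0$.
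\end{proof}

\subsection{The claims in Lemma~\ref{lem:invisible}}

\begin{proof}[Proof of Claim~\ref{cla:dim}]
Given $A$, use (a) to choose $y\in Y$ with $K^A(y)>(1-\ve^2)|y|$. By Observation~\ref{obs:scales} there is an $M\in\cU$ such that, for all $n\in M$,
\[K^A(y_n)>(1-\ve^2)|y_n|\,,\qquad|y_n|\ge2^n\,,\]
and $|y_{n'}|\le\ve^2|y_n|$ for all $n'<n$ in $M$. Let the oracle $B$ encode $A$ and the whole sequence $y$, and let $\omega\in\{0,1\}^\infty$ be random relative to $B$. Let $z$ agree with $y_n$ on $(\ve|y_n|,|y_n|]$ for each $n\in M$, and with $\omega$ at all other positions. Then $\varphi_d(z)\in E$.

Let $k\in\N$ be large. Let $n$ be the largest member of $M$ with $\ve|y_n|<k$, and put $R=|y_n|$. Let $\sigma$ consist of the bits of $z$ at the positions in $(\ve R,\min\{k,R\}]$. Let $\tau$ consist of the bits of $z$ at the positions in $(\ve^2R,\ve R]\cup(R,k]$, where the second interval may be empty. Then $\sigma$ is part of $y_n$, $\tau$ is part of $\omega\rs k$, and
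\[|\sigma|+|\tau|\ge k-\ve^2R\,.\]
Since $n\le R<k/\ve$, the number $n$ and all these intervals can be specified with $O(\log k)$ bits.

The string $y_n$ is described by a program for $\sigma$ together with its other $R-|\sigma|$ bits. Hence
\[K^A(\sigma)\ge|\sigma|-\ve^2R-O(\log k)\,.\]
The same argument for $\omega\rs k$ gives $K^B(\tau)\ge|\tau|-O(\log k)$. Since $\sigma$ can be computed from $B$ and $O(\log k)$ bits, it follows that
\[K^A(\tau|\sigma)\ge|\tau|-O(\log k)\,.\]
By the chain rule,
\begin{align*}
K^A(z\rs k)&\ge K^A(\sigma)+K^A(\tau|\sigma)-O(\log k)\\
&\ge k-2\ve^2R-O(\log k)\\
&\ge(1-2\ve)k-O(\log k)\,.
\end{align*}
The claim now follows from (\ref{eq:digits}).
\end{proof}

\begin{proof}[Proof of Claim~\ref{cla:null}]
Fix $\theta\in\R^{d-1}$. For a large integer $R$, put $b=\lceil\ve R\rceil$ and $c=\lfloor R/d\rfloor$. Since $\ve\le1/(3d^2)$,
\begin{equation}\label{eq:room}
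c-2db\ge R/(3d)-O(1)\,.
\end{equation}
Dirichlet's theorem on simultaneous approximation gives an integer $q$ with $1\le q\le2^{2b(d-1)}$ and $\|q\theta_i\|\le2^{-2b}$ for every coordinate $\theta_i$ of $\theta$. Let
\[N(R)=2^bq\le2^{(2d-1)b}\,.\]

Suppose that $z$ agrees with a string $y_n$ of length $R$ on $(\ve R,R]$. Split $x=\varphi_d(z)$ as
\[x=x^{\mathrm{head}}+x^{\mathrm{mid}}+x^{\mathrm{tail}}\,,\]
where the three terms consist, in each coordinate, of digits $1$ to $b$, digits $b+1$ to $c$, and the later digits. The digits of $x^{\mathrm{mid}}$ occupy positions in $(bd,cd]\subseteq(\ve R,R]$ of $z$, so $x^{\mathrm{mid}}$ depends only on $y_n$. The vector $2^bx^{\mathrm{head}}$ has integer coordinates in $[0,2^b)$, so
\[\big\|N(R)\,\pi_\theta(x^{\mathrm{head}})\big\|\le(d-1)2^{-b}\,.\]
The coordinates of $x^{\mathrm{tail}}$ lie in $[0,2^{-c}]$. By (\ref{eq:room}), for all sufficiently large $R$,
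\[\big|N(R)\,\pi_\theta(x^{\mathrm{tail}})\big|\le\Big(1+\sum_i|\theta_i|\Big)2^{(2d-1)b-c}\le2^{-b}\,.\]

For $y\in Y$, let $w(y)_n$ consist of the first $\ell_n$ binary digits of the fractional part of $N(R)\,\pi_\theta(x^{\mathrm{mid}})$, where $R=|y_n|$ and $x^{\mathrm{mid}}$ is read from $y_n$. Then $w(y)$ is a word of length $\ell$. Write $0.w$ for the dyadic rational with digits $w$. For most $n$ we have $\ell_n\le\ve R\le b$. So if $z$ follows $y$, then
\begin{equation}\label{eq:near}
\big\|N(|y_n|)\,\pi_\theta(\varphi_d(z))-0.w(y)_n\big\|\le(d+1)2^{-\ell_n}\quad\text{for most }n\,.
\end{equation}

By (b), some list $Z$ of size at most $2^\ell/(n^2|\Lambda|)$ covers $\{w(y):y\in Y\}$. Replacing $Z_n$ by the empty set where necessary, we may assume that the size bound holds for every $n\ge1$. Put $N(R)=1$ for the finitely many $R$ at which it is not yet defined, and let
\[G_n=\bigcup_{R\in\Lambda_n}\ \bigcup_{w\in Z_n}\big\{v\in\R:\|N(R)v-0.w\|\le(d+1)2^{-\ell_n}\big\}\,.\]
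Each $N(R)$ is a positive integer, so $G_n$ has period $1$, and its measure in $[0,1]$ is at most
\[|\Lambda_n|\,|Z_n|\cdot2(d+1)2^{-\ell_n}\le2(d+1)/n^2\,.\]
By (\ref{eq:near}), every point of $\pi_\theta(E)$ lies in $G_n$ for most $n$, and hence for infinitely many $n$. The Borel--Cantelli lemma shows that $\pi_\theta(E)$ is null.
\end{proof}

\subsection{The claims in Lemma~\ref{lem:chain}}

\begin{proof}[Proof of Claim~\ref{cla:thin}]
For $\eta\le\xi$, let $w^\eta$ be the word obtained by interleaving the $g$ samples of $y^\eta$ bit by bit. Its length is $g\ell\ge2^r$. The set $\{w^\eta:\eta\le\xi\}$ is small, so Theorem~\ref{thm:log}, with $\ve=1/20$, gives an oracle $A$ for it.

Let $z\in X_\xi$, as witnessed by $\eta$. Choose a scale $a$ with $r\le a\le2^r$ and $K^A(w^\eta\rs a)\le\frac1{20}\log a$, and put $k=\lfloor a/g\rfloor$. Since $g\le(\log a)^2$ and $a\le\ell$, we have $\sqrt a\le k\le\ell$. The prefix $w^\eta\rs a$ contains the first $k$ bits of every sample of $y^\eta$. So $z\rs(u+k)$ can be computed from this prefix, the number $u$, the first $u$ bits of $z$, and the index $i\le4^u$ of the sample that occurs in $z$. As $u\le\log\log a$, this gives
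\[K^A\big(z\rs(u+k)\big)\le\tfrac1{20}\log a+O(u)\le\tfrac1{10}\log a\le\tfrac15\log(u+k)\,.\]
This holds for most $n$, and $u+k$ is a scale, so (\ref{eq:thin}) holds for $z$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cla:outer}]
Let $C\subseteq\{0,1\}^\infty$ be closed with $\mu(C)>0$. For a string $\sigma$, let $f(\sigma)\in[0,1]$ be the conditional measure of $C$ among the sequences that extend $\sigma$. Then $f(\sigma)$ is the average of $f$ over the extensions of $\sigma$ of any given length.

Call a string $y$ of length $2\ell_n$ \emph{bad at $n$} if there is a string $\sigma$ of length $u_n$ such that
\[f(\sigma\gamma_i(y))<f(\sigma)-2^{-n}\qquad\text{for all }i\le g_n\,.\]
When $y$ is uniformly random, its samples are uniformly distributed and pairwise independent. For fixed $\sigma$, the average of the numbers $f(\sigma\gamma_i(y))$ thus has mean $f(\sigma)$ and variance at most $1/g_n$. By Chebyshev's inequality and a union bound over $\sigma$, the fraction of strings that are bad at $n$ is at most
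\[2^{u_n}\cdot4^n/g_n=4^n2^{-u_n}\,.\]
This is at most $1/n^2$ for most $n$, since $u$ is a scale. By hypothesis, the list of bad strings does not cover $Y$. So there is an $\eta<\kappa$ such that, for most $n$, the string $y^\eta_n$ is not bad at $n$.

Let $M\in\cU$ be a set of such $n$. By Observation~\ref{obs:scales} we may assume that $u_{n'}+\ell_{n'}\le u_n$ for all $n'<n$ in $M$. After deleting finitely many members, we may also assume that $\sum_{n\in M}2^{-n}<\mu(C)$.

Build a sequence $z$ from left to right. When the current prefix has length $u_n$ for some $n\in M$, append a sample of $y^\eta_n$ that decreases $f$ by at most $2^{-n}$. At every other step, append one bit that does not decrease $f$. The value of $f$ always remains at least
\[\mu(C)-\sum_{n\in M}2^{-n}>0\,.\]
Every prefix of $z$ therefore extends to a member of $C$. Since $C$ is closed, $z\in C$, and $z\in X_\eta$ by construction.
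\end{proof}

\end{document}
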